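\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\p}{\mathbb P}
\newcommand{\cE}{\mathcal E}\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\exc}{\operatorname{exc}}
\begin{document}

\title{Curvature of the limit shape and exact fluctuation exponents for long-range percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider long-range percolation on $\Z^d$, $d\ge2$, with all nearest-neighbor bonds open and connection probabilities asymptotic to $\beta|u-v|^{-s}$. For $s>2d$ the graph distance is asymptotic to a norm. We prove that for $s$ slightly above $2d$ and every $\beta>0$, the unit sphere of this norm is $C^{1,1}$ and has positive, finite curvature for almost every normal direction. For all $2d<s<(5d+1)/2$ we show that in a direction of positive, finite curvature, the distance fluctuates on the scale $n^\chi$ and geodesics wander on the scale $n^\xi$, where
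\[
\chi=\frac{d+1}{2s-3d+1},\qquad \xi=\frac{s-d+1}{2s-3d+1}.
\]
For $s$ close to $2d$ this determines both exponents on the lattice, in a set of directions of positive measure, with no hypothesis on the limit shape.
\end{abstract}

\tableofcontents

\section{Introduction}

Long-range percolation adds random shortcuts to $\Z^d$, and a basic problem is to determine their effect on the graph distance $D$, also known as the chemical distance. We work with the following version of the model. Fix $d\ge2$ and $\beta,s>0$. Distinct vertices $u,v$ are joined, independently of all other pairs, with probability
\begin{equation}\label{model}
1-\exp\Big(-\beta\int_{u+[0,1)^d}\int_{v+[0,1)^d}|x-y|^{-s}\,dx\,dy\Big).
\end{equation}
For $s\ge 2d$ this equals $1$ when $\|u-v\|_\infty=1$, so the graph is connected. For $s=2d$ it is the model of B\"aumler \cite{B1,B2}. The growth of $D(0,x)$ is governed by $s$:
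\begin{itemize}
\item If $s<2d$, it is at most polylogarithmic in $|x|$ \cite{BKPS,Bis,CGS}.
\item If $s=2d$, it is of order $|x|^{\theta}$ \cite{B1,DS}, and the metric has a scaling limit \cite{DFH}. The exponent $\theta\in(0,1)$ is continuous and strictly decreasing in $\beta$ \cite{B2}, but its value is unknown.
\item If $s>2d$, it is linear \cite{Ber}. There is a norm $\mu$ on $\R^d$ with $D(0,x)=\mu(x)+o(|x|)$ almost surely; see \cite{B3} for a general shape theorem.
\end{itemize}

This paper concerns the last regime, where the exponents of interest describe fluctuations. One expects that $D(0,x)-\mu(x)$ is of order $|x|^\chi$, and that geodesics deviate from a straight line by $|x|^\xi$. If the unit ball of $\mu$, the \emph{limit shape}, is curved, then a detour of width $n^\xi$ costs $n^{2\xi-1}$. The longest edge within reach of such a detour has length $n^{(1+(d-1)\xi)/(s-d)}$. Setting both equal to $n^\chi$ gives
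\begin{equation}\label{exponents}
\chi=\frac{d+1}{2s-3d+1},\qquad \xi=\frac{1+\chi}2=\frac{s-d+1}{2s-3d+1}.
\end{equation}
There are two obstacles to making this rigorous. A geodesic gains far more than $n^\chi$ from its many shorter edges, so all scales must be controlled. More seriously, the lattice model is not isotropic, and the curvature of its limit shape has to be proved. We deal with both.

\subsection{Main results}

Call $(v,p)\in\R^d\times\R^d$ a \emph{supporting pair} if $\mu(v)=p\cdot v=1$ and $p\cdot x\le\mu(x)$ for all $x$. Thus $p$ is an outer normal of the limit shape at $v$. The pair is \emph{curved} if there are $0<c<C<\infty$ such that
\begin{equation}\label{curved}
c|w|^2\le\mu(v+w)-1\le C|w|^2\qquad\text{for all }w\perp p\text{ with }|w|\le1 .
\end{equation}

\begin{theorem}\label{thm:shape}
Let $d\ge2$, $\beta>0$ and $2d<s\le2d+\frac1{1000d}$. Then $\mu$ is differentiable away from the origin, and its gradient is Lipschitz on the unit sphere. For almost every direction of $p$, the supporting pair $(v,p)$ is curved. The directions of the corresponding vectors $v$ form a set of positive surface measure.
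\end{theorem}

The next two theorems hold in a larger range of $s$, namely whenever $\frac12<\chi<1$. We put $\tau=\frac{2s-3d+1}{2}$.

\begin{theorem}\label{thm:fluct}
Let $d\ge2$, $\beta>0$ and $2d<s<\frac{5d+1}2$, and let $(v,p)$ be curved. Let $T_n$ be either the point $nv$ or the half-space $\{x:p\cdot x\ge n\}$. There are $0<c<C<\infty$ such that for all large $n$ and all $1\le t\le cn^{1-\chi}$,
\[
\p\big(D(0,T_n)\ge n+tn^\chi\big)\le Ce^{-ct^2},\qquad
ct^{-\tau}\le\p\big(D(0,T_n)\le n-tn^\chi\big)\le Ct^{-\tau}.
\]
Moreover, $cn^\chi\le\inf_{m\in\R}\E|D(0,T_n)-m|\le\E|D(0,T_n)-n|\le Cn^\chi$.
\end{theorem}

\begin{theorem}\label{thm:wander}
Under the same assumptions, for every $\eps>0$ there is $K$ such that for large $n$, with probability at least $1-\eps$, all geodesics from $0$ to $nv$ stay within distance $Kn^\xi$ of the line $\R v$. There is also $c>0$ such that for large $n$, with probability at least $c$, none of them stays within distance $cn^\xi$ of this line.
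\end{theorem}

\begin{corollary}
Let $2d<s\le2d+\frac1{1000d}$. For almost every normal direction, the distance to a far half-space has fluctuation exponent $\chi$. For a set of directions of positive measure, the point-to-point distance has fluctuation exponent $\chi$ and wandering exponent $\xi$.
\end{corollary}

In contrast to $\theta$, the exponents \eqref{exponents} do not depend on $\beta$. Both tend to $1$ as $s\downarrow2d$. The constant $\frac1{1000d}$ comes from the proof and has not been optimized. We do not prove that \emph{every} direction is curved, nor that the rescaled fluctuations converge in law.

\subsection{The continuous model}

Let $\cE$ be a Poisson process of unordered pairs $\{x,y\}\subset\R^d$ with $|x-y|>1$, whose intensity $\nu$ has density $\beta|x-y|^{-s}$. We call the elements $e=\{x,y\}$ of $\cE$ \emph{edges} and write $|e|=|x-y|$. Pairs of lattice points are called \emph{bonds}. The \emph{unit bonds}, with $\|u-v\|_\infty=1$, are always open, and each edge $\{x,y\}$ opens the bond $\{\lfloor x\rfloor,\lfloor y\rfloor\}$. As in \cite{B2}, this produces the law \eqref{model}.

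The law of $\cE$ is rotation invariant, but the rounding and the unit bonds are not. Rotating $\cE$ before rounding therefore couples the distances in different directions in a nontrivial way. The proof of Theorem \ref{thm:shape} is an analysis of this coupling to second order in the angle.

\subsection{Notation}

We write $a=s-2d>0$, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the supremum norm. For $x,y\in\R^d$ we set $D(x,y)=D(\lfloor x\rfloor,\lfloor y\rfloor)$, and distances between sets are minima. Note that $D(x,y)\le\|x-y\|+1$ and $\mu\le\|\cdot\|$. The distance that uses only unit bonds and edges shorter than $\Lambda$ is $D^\Lambda$, so $D^\infty=D$. We write $D^\Lambda(x,y;\cE)$ to display the configuration. For an integer $R$, the \emph{$R$-cubes} are the sets $Q_j=Rj+[0,R)^d$, $j\in\Z^d$. Constants $c,C$ may change from line to line and depend on $d,s,\beta$.

\subsection{Related work}

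Curvature of the limit shape is a standard unproved hypothesis in lattice first-passage percolation \cite{New,ADH}. Bakhtin and Dow \cite{BD} obtained differentiability for continuum models by deforming the environment linearly, and our rotation coupling is in that spirit. A recent preprint \cite{OAI} proves strict convexity and $C^1$ regularity for exponential weights on $\Z^2$. These two properties do not imply \eqref{curved} in any direction. We are not aware of an earlier proof of \eqref{curved} for a chemical distance on $\Z^d$. The relation $\chi=2\xi-1$ was derived by Chatterjee \cite{Ch}, assuming that the exponents exist in a strong sense. For recent variance bounds in isotropic models, see \cite{BSS}.

The heuristic behind \eqref{exponents} is the Flory argument for growth models with heavy-tailed noise \cite{Zh,Kr,BBP}. Hambly and Martin \cite{HM} treated last-passage percolation in the regime where the largest weights dominate the leading order, and \cite{GGN,BSV} treat its boundary. In dimension one, Chatterjee and Dey \cite{CD} proved stable limit laws for long-range first-passage percolation in the linear regime.

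We use several known ideas. Inserting shortcuts along a geodesic, one scale at a time, is the method of \cite{B2}. The slowly varying rotation in Section \ref{sec:local} is a Mermin--Wagner type deformation. The first moment bound in Section \ref{sec:count} is of the kind used by Berger and Torri \cite{BT}, and Section \ref{sec:mean} adapts the convex hull argument of Alexander \cite{Al}.

\section{Technical preliminaries}

We use the Mecke formula \cite[Chapter 4]{LP}: the expectation of $\sum f(e_1,\dots,e_k;\cE)$ over distinct edges of $\cE$ equals $\int\E f(e_1,\dots,e_k;\cE\cup\{e_1,\dots,e_k\})\,d\nu^{\otimes k}$. We also use the van den Berg--Kesten--Reimer (BKR) inequality \cite{Re}: the probability that several events are guaranteed by the states of disjoint sets of bonds is at most the product of their probabilities. All our concentration estimates come from the following lemma.

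\begin{lemma}\label{lem:transport}
Let $\omega=(\omega_i)$ be a finite family of independent Bernoulli variables, and let $w_i\ge0$. Suppose that functions $f,g$ and sets $I(\omega)$ satisfy
\[
f(\omega')\le g(\omega)+\sum_{i\in I(\omega)}w_i\one\{\omega_i'\ne\omega_i\}\qquad\text{for all }\omega,\omega'.
\]
Put $S=\sum_{i\in I(\omega)}w_i^2$. Then for $\lambda>0$,
\[
\E e^{-\lambda(g+\lambda S/2)}\le e^{-\lambda\E f},\qquad \E e^{\lambda f}\le e^{\lambda\E g+\lambda^2\E S/2}.
\]
\end{lemma}

\begin{proof}
For a coupling $(\omega,\omega')$ of two laws, let $\pi_i=\p(\omega_i'\neq\omega_i\mid\omega)$. Then
\[
\E f(\omega')\le\E\big[g(\omega)+\tfrac\lambda2S(\omega)\big]+\tfrac1{2\lambda}\E\sum\pi_i^2 .
\]
Suppose that one of the two laws, in either order, is the product law $P$, and call the other $Q$. Marton's transport inequality (\cite{Ma}, \cite[Theorem 1]{Sa}) provides a coupling with $\E\sum\pi_i^2\le2H(Q|P)$, where $H$ is relative entropy. For the first bound let $\omega$ have law $Q\propto e^{-\lambda(g+\lambda S/2)}P$. For the second let $\omega'$ have law $Q\propto e^{\lambda f}P$.
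\end{proof}

Since $D$ is Lipschitz, the shape theorem implies that
\begin{equation}\label{shape}
R^{-1}\max_{\|x\|,\|y\|\le R}|D(x,y)-\mu(x-y)|\to0\quad\text{in probability.}
\end{equation}
Fix $c_0\in(0,\frac18)$ with $\mu\ge2c_0\|\cdot\|$. Given $R$, we cut a path into \emph{moves}. A move that starts in the $R$-cube $Q_j$ ends when it leaves $\bigcup_{\|i-j\|\le1}Q_i$, or after $\lceil c_0R\rceil$ steps if it has not left by then. It is \emph{fast} in the first case and \emph{slow} in the second. The last move may be incomplete.

\begin{lemma}\label{lem:moves}
There is $R_0$ such that the following holds for all $R\ge R_0$.
\begin{enumerate}
\item[(a)] For each $K$ we have $\p(D(Q_0,Q_j)\le KR)\le C_K(1+\|j\|)^{-s}$.
\item[(b)] For $N\ge1$, with probability at least $1-Ce^{-N}$, every self-avoiding path from $Q_0$ with at most $NR$ steps has at most $N$ fast moves.
\end{enumerate}
Furthermore:
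\begin{enumerate}
\item[(c)] For $n\ge r\ge1$, with probability at least $1-Ce^{-n/r}$, every self-avoiding path from a given point with at most $n$ steps uses at most $Cn/r$ edges of length at least $r$. If it uses none, it stays within distance $Cn$ of that point.
\end{enumerate}
\end{lemma}

\begin{proof}
A fast move from $Q_0$ to $Q_j$ exists with probability at most $\eps_R\|j\|^{-s}$, where $\eps_R\to0$. For $\|j\|=2$ this follows from \eqref{shape}. For $\|j\|\ge3$ the move requires an edge that is present with probability at most $CR^{-a}\|j\|^{-s}$. The function $(1+\|j\|)^{-s}$ bounds its own convolution square up to a constant. By the BKR inequality, a self-avoiding path from $Q_0$ to $Q_j$ with $k$ fast moves and $m$ other moves therefore exists with probability at most $C^{m+k}\eps_R^k(1+\|j\|)^{-s}$. A path with at most $NR$ steps has $m\le N/c_0+1$, and summation gives (a) and (b).

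For (c), apply (b) with $R=\lfloor r/(5d)\rfloor$, since an edge of length at least $r$ then ends a fast move. For bounded $r$ the claim is trivial.
\end{proof}

Given $\Lambda\in(1,\infty]$ and points $o,o'$, define the \emph{excess} of a set $B$ by
\[
\exc(B)=D^\Lambda(o,B)+D^\Lambda(B,o')-D^\Lambda(o,o').
\]
The next lemma shows that for small $a$, the union of all near-geodesics is not much larger than a single path.

\begin{lemma}\label{lem:few}
Let $R\ge R_0$, $\Lambda\ge4dR$ and $n\ge\max(R,|o-o'|)$. For every integer $K\ge1$, the expected number of $R$-cubes with excess at most $KR$ is at most $C_K\big(R^a\,n/R+(n/\Lambda)^d\big)$.
\end{lemma}

\begin{proof}
By Fatou's lemma we may take $\Lambda<\infty$, so that all events below depend on finitely many bonds. Write $T=D^\Lambda(o,o')$ and $K'=K+6$. Let $\exc(Q)\le KR$, let $z$ be a vertex of $Q$, and take geodesics $\pi_1$ from $o$ to $z$ and $\pi_2$ from $z$ to $o'$. Let $w$ be the first vertex of $\pi_1$ that lies on $\pi_2$. Then $\pi=\pi_1[o,w]\cup\pi_2[w,o']$ is self-avoiding and has length at most $T+(K+2)R$. The path $\pi_2[z,w]$ has at most $K'R$ steps and shares no bond with $\pi$.

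If $\pi$ ends within $K'R$ steps of $w$, then $D(Q,o')\le2K'R$. The expected number of such cubes is bounded, by Lemma \ref{lem:moves}(a). Otherwise let $w'$ be the vertex $K'R$ steps after $w$, and let $Q_1\ni w$ and $Q_2\ni w'$ be $R$-cubes. The events
\[
\{D^\Lambda(Q,Q_1)\le K'R\},\quad\{D^\Lambda(Q_1,Q_2)\le K'R\},\quad
\mathcal A_{Q_1,Q_2}=\{D^\Lambda(o,Q_1)+D^\Lambda(Q_2,o')\le T-4R\}
\]
occur disjointly. Indeed, the last one is guaranteed by the bonds of $\pi$ outside $[w,w']$ together with the closed bonds. Apply the BKR inequality. The first probability has a bounded sum over $Q$.

Suppose that the centers of $Q_1,Q_2$ are at distance at most $\Lambda/2$. The second probability is at most $C_KR^a\nu(Q_1,Q_2)$, where $\nu(Q_1,Q_2)$ is the intensity of edges between the cubes. On $\mathcal A_{Q_1,Q_2}$, all such edges have length in $[R,\Lambda)$, and adding any one of them decreases $T$. By the Mecke formula, $\sum\nu(Q_1,Q_2)\p(\mathcal A_{Q_1,Q_2})$ is at most twice the expected number of edges of length at least $R$ that lie on every geodesic. This number is at most $Cn/R$ by Lemma \ref{lem:moves}(c).

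For the remaining pairs, the second probability sums over $Q_2$ to at most $C_K(R/\Lambda)^d$. Also $\mathcal A_{Q_1,Q_2}\subset\{D(o,Q_1)\le2n\}$, and the probabilities of these events sum to at most $C(n/R)^d$, by Lemma \ref{lem:moves}(a) at scale $\lceil n\rceil$.
\end{proof}

\section{Regularity of the limit shape}

In this section we prove Theorem \ref{thm:shape}, so $a\le\frac1{1000d}$. Fix a two-dimensional subspace, and let $R_t$ be the rotation by the angle $t$ in it. No constant will depend on the subspace. Put
\[
D_t^\Lambda(x,y)=D^\Lambda(R_tx,R_ty;R_t\cE),\qquad \nabla_h^2f=f_h+f_{-h}-2f_0 .
\]

Fix $\Lambda,o,o'$ and choose, by a measurable rule, a $D^\Lambda$-geodesic $\gamma$ from $o$ to $o'$ together with edges that open its bonds. Given $\ell\le\Lambda$, an edge is \emph{short} if $|e|<\ell$ and \emph{long} if $\ell\le|e|<\Lambda$. A \emph{list} is a sequence of distinct oriented long edges. Its \emph{gaps} are the pairs $(x,y)$ where $x$ is the exit point of one edge and $y$ the entry point of the next; the first gap starts at $o$ and the last ends at $o'$. The \emph{cost} of a list is its number of edges plus the sum of $D^\ell$ over its gaps. The long edges of $\gamma$ form a list $\Pi$ of minimal cost $T=D^\Lambda(o,o')$. Define
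\[
\Psi_\ell(h)=\sum_{(x,y)\text{ gap of }\Pi}\nabla_h^2D^\ell(x,y).
\]
This is the second difference of the distance when the long edges of $\gamma$ are kept and everything between them is optimized anew. Keeping fewer edges can only help, and changes nothing at angle zero. Hence
\begin{equation}\label{mono}
\nabla_h^2D^\Lambda(o,o')\le\Psi_{\ell'}(h)\le\Psi_\ell(h)\qquad(\ell\le\ell'\le\Lambda).
\end{equation}

The main idea is to show that $\E\Psi_\ell(h)\approx\frac14\E\Psi_\ell(2h)$ when $\ell=h^{-20}$. One can then alternately increase $\ell$ and halve $h$, while $\E\Psi_\ell(h)/h^2$ grows only by summable errors. The difference $\Psi_\ell(2h)-4\Psi_\ell(h)$ is a fourth difference in the angle. A summation by parts turns it into the product of two small quantities: the probability that a local rotation changes the list, and the second difference of a single gap. All our estimates lose powers of $\ell^a$, which is why $a$ must be small.

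\subsection{Three local estimates}

Let $\ell$ be a large integer, and put
\[
L=\lceil\ell^{1+2a}\rceil,\qquad M=\ell^{2ad}.
\]
An event is \emph{very likely} if its complement has probability $O(\ell^{-K})$ for every $K$. An \emph{$\ell$-path} uses only unit bonds and short edges. By Lemma \ref{lem:moves}(c), very likely the $\ell$-paths with $O(L)$ steps from a given point stay within distance $O(L)$ of it. We refer to this as \emph{confinement}.

\begin{lemma}\label{lem:shortcut}
Very likely, every $\ell$-path with $L$ steps from a given vertex $x$ can be replaced by a strictly shorter path that stays within distance $CL$ of $x$ and uses only edges shorter than $C\ell$.
\end{lemma}

\begin{proof}
Condition on the short edges. By confinement and a union bound, it suffices to treat one $D^\ell$-geodesic with $L$ steps for each possible endpoint. Let $R$ be a large constant multiple of $\ell$. By Lemma \ref{lem:moves}(b), we may assume that this geodesic has at least $L/R$ slow moves. As it is a geodesic, vertices $k$ steps apart are at least $k$ apart in $\|\cdot\|$. So any edge joining the $(c_0R/4)$-neighborhoods of the two ends of a slow move shortens the path, and has length in $[\ell,C\ell)$. These sets of edges are disjoint for different slow moves, and each has intensity at least $c\ell^{-a}$. They are all empty with probability at most $\exp(-c\ell^{-a}L/R)\le\exp(-c\ell^a)$.
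\end{proof}

\begin{lemma}\label{lem:deform}
Let $0\le h\le c$, and let $\Phi:\R^d\to\R^d$ be such that $\Phi-\mathrm{id}$ is $h$-Lipschitz. Let $\Theta$ be a bijection of the space of short edges that preserves $\nu$ and lengths. Suppose that the endpoints of $\Theta e$ lie within $h|e|$ of the images under $\Phi$ of the endpoints of $e$. If $|x-y|\le KL$, then very likely
\[
D^\ell(\Phi x,\Phi y;\Theta\cE)\le D^\ell(x,y;\cE)+C_KL\big(h\log\ell+\ell^{-1/4}\big).
\]
\end{lemma}

\begin{proof}
Call an edge \emph{tiny} if it is shorter than $r=\ell^{1/4}$, and let $\mathcal G$ be generated by the other edges. Removing a bond opened by a tiny edge from a path costs at most $r+1$ steps. Apply Lemma \ref{lem:transport} conditionally on $\mathcal G$, with $f=g$ and $S\le Cr^2L$. It shows that each of the two distances is within $L/r$ of its conditional mean, except with probability $2\exp(-c\ell^{2a})$. It remains to compare the conditional means. For this we may couple the tiny edges in any way we like.

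Let $U$ be uniform on $[0,1)^d$ and independent of $\cE$, and put $\psi(u)=\lfloor\Phi(u)+U\rfloor$ for $u\in\Z^d$. Then
\[
\E\|(\psi(u)-u)-(\psi(u')-u')\|\le Ch|u-u'|.
\]
Call $u$ \emph{rigid} if $\psi-\mathrm{id}$ is constant on $u+\{-1,0,1\}^d$. This fails with probability at most $Ch$. If $\psi(u)=\psi(u')$ then $\|u-u'\|\le1$, so $\psi$ is injective on the rigid vertices. Assign each rounded tiny edge to its lexicographically smaller endpoint. Translate those assigned to a rigid vertex $u$ by $\psi(u)-u$, discard the others, and sample fresh ones at the vertices not of the form $\psi(u)$ with $u$ rigid. Given $\mathcal G$, the resulting bonds have the correct law.

Take a geodesic for $D^\ell(x,y;\cE)$ and join the images under $\psi$ of its consecutive vertices in the new configuration. Averaged over $U$, a unit bond now costs at most $1+Ch$, a tiny edge at most $1+Ch|e|$, and any other edge at most $C+Ch|e|$. By Lemma \ref{lem:moves}(c) at the dyadic scales up to $\ell$, very likely the geodesic has $\sum|e|\le CL\log\ell$ and at most $CL/r$ edges that are not tiny. Both quantities are always at most $CL\ell$, so very likely their conditional means obey bounds of the same form.
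\end{proof}

Call an $\ell$-cube $Q$ \emph{thin} if the short edges have the following property. Whatever long edges are added to them, provided that at most $M$ have an endpoint within distance $L$ of $Q$, every sphere of the resulting graph metric contains at most $C_*M\ell^{d-1+a}$ vertices of $Q$.

\begin{lemma}\label{lem:thin}
For a suitable constant $C_*$, the cube $Q$ is thin on a very likely event that depends only on the short edges within distance $L$ of $Q$.
\end{lemma}

\begin{proof}
Let $K$ be a large integer. Enclose $Q$ in a cube of side $K^J\in[\ell,K\ell)$, and subdivide repeatedly into $K^d$ children. For a cube $P$ of side $R$ in this hierarchy, write $kP$ for the concentric cube of side $kR$. Let $D_P$ be the distance that uses unit bonds and the edges inside $C_0P$ shorter than $\min(R,\ell)$. Call $P$ \emph{regular} if $|D_P(z,w)-\mu(z-w)|\le R/K$ for all $z,w\in7P$. By \eqref{shape}, for a large constant $C_0$ this has probability tending to $1$ as $R\to\infty$. Set
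\[
W(P)=K\one\{P\text{ is not regular}\}+\#\{e:R\le|e|<\ell,\ e\text{ has an endpoint in }3P\}.
\]

Let $\Sigma$ be a sphere with center $y$. Let $n(P)$ count the points of $3P$ that are equal to $y$ or are endpoints of long edges. We claim that
\begin{equation}\label{children}
\Sigma\text{ meets at most }C_1K^{d-1}\big(1+W(P)+n(P)\big)\text{ children of }P,
\end{equation}
where $C_1\ge1$ does not depend on $K$. We may assume that $P$ is regular. From $z\in\Sigma\cap P$, follow a geodesic towards $y$. Stop at the first vertex $w=w(z)$ where it reaches $y$, is about to use an edge of length at least $\min(R,\ell)$, or has left $3P$. Comparing with the paths to $y$ through $w$ gives
\[
\mu(z'-w)\ge\mu(z-w)-2R/K\qquad\text{for all }z'\in\Sigma\cap P .
\]
So the points $z$ with a given $w(z)\in3P$ lie in a $\mu$-shell of thickness $2R/K$, which meets at most $CK^{d-1}$ children. Sort the other points into boundedly many classes, such that in the $i$-th class $(w-z)/\mu(w-z)$ is within $\mu$-distance $\frac12$ of a fixed vector $v_i$. Then $\mu(w-z-tv_i)\le\mu(w-z)-t/2$ for $0\le t\le cR$. Hence $\Sigma\cap P$ can come within $O(R/K)$ of such a point $z+tv_i$ only if $t=O(R/K)$. Each tube of width $R/K$ parallel to $v_i$ therefore meets $O(1)$ children containing points of class $i$. This proves \eqref{children}.

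Put $m_j=3^d(2M+1)(3C_1K^{d-1})^j$. Call a nonempty family of cubes of generation $j$ \emph{admissible} if it has at most $m_i$ ancestors in generation $i$, for every $i\le j$. There are at most $\prod_{i<j}2^{K^dm_i}\le e^{K^dm_j}$ such families. Regularity has finite range of dependence, and the edge counts are Poisson with mean $O(R^{-a})$. So for side lengths above some $R_1(K)$, each admissible family satisfies $\E\exp\big((K^d+2)\sum W(P)\big)\le e^{m_j}$. With probability at least $1-\sum_je^{-m_j}$, we then have $\sum W(P)\le m_j$ for all these families at once.

On this event, \eqref{children} and induction show that the cubes meeting $\Sigma$ form an admissible family in each generation, down to bounded side length. Thus $|\Sigma\cap Q|\le C_KM(3C_1)^JK^{(d-1)J}$. Choose $K$ with $3C_1\le K^a$.
\end{proof}

\subsection{A local rotation}\label{sec:local}

In this subsection we assume that
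\begin{equation}\label{standing}
\ell^{-1/4}\le h\le c,\qquad \Lambda\ge4dL,\qquad n\ge\max(L,|o-o'|),\qquad (n/\Lambda)^d\le n/L .
\end{equation}
Let $(\phi_z)_{z\in L\Z^d}$ be a partition of unity by $(C/L)$-Lipschitz functions, with $\phi_z$ supported in $z+[-L,L]^d$. Choose $L<\rho_1<\rho_2<\rho_3<\rho_4$, each a sufficiently large constant multiple of the previous one. For $z\in L\Z^d$ let $U_i$ be the Euclidean ball of radius $\rho_i$ around $z$, and let $B_z=z+[-\rho_4,\rho_4)^d$. Let $N_z$ be the number of long edges with an endpoint in $B_z$.

Write $R^z_t$ for the rotation $R_t$ centered at $z$. Fix a $(C/L)$-Lipschitz function $\varphi$ that equals $1$ on $[0,\rho_2]$ and $0$ on $[2\rho_2,\infty)$, and put $\Phi_t(x)=R^z_{t\varphi(|x-z|)}x$. We define a flow $\Theta_t$ on edges.
\begin{itemize}
\item An edge of length at most $2\rho_1$ with midpoint $x$ is rotated by $R^z_{t\varphi(|x-z|)}$.
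\item A longer edge with an endpoint $x\in U_1$ is translated by $R_t^zx-x$.
\item All other edges stay fixed.
\end{itemize}
This flow preserves $\nu$ and lengths. Every endpoint in $U_1$, and every edge inside $U_2$, follows the rotation $R^z_t$. No endpoint moves by more than $C|t|L$.

We call $z$ \emph{good} if the following conditions hold for $t=\pm h$.
\begin{enumerate}
\item[(G1)] Confinement and the conclusion of Lemma \ref{lem:shortcut} hold for $\cE$, $\Theta_t\cE$ and $R_t^z\cE$ at all starting points in $U_3$, and for $R_t\cE$ at all starting points in $R_tU_3$.
\item[(G2)] For all $x,y\in U_3$,
\begin{align*}
|D^\ell(\Phi_tx,\Phi_ty;\Theta_t\cE)-D^\ell(x,y)|&\le ChL\ell^a,\\
|D^\ell(R_t^zx,R_t^zy;R_t^z\cE)-D_t^\ell(x,y)|&\le CL\ell^{-1/4}.
\end{align*}
\item[(G3)] Every $\ell$-cube meeting $U_3$ is thin.
\item[(G4)] $N_z\le M$.
\end{enumerate}
Both bounds in (G2) come from Lemma \ref{lem:deform}, applied to a map and to its inverse; for the second bound the map is a translation. Thus (G1)--(G3) hold on a very likely event that depends only on the edges with both endpoints in $B_z$.

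\begin{lemma}\label{lem:bad}
For every $K$,
\[
\sum_z\E\big[N_z^3;\,\exc(B_z)\le KL\big]\le C_KM^3L^a\,\frac nL,\qquad
\sum_z\p(\gamma\text{ visits }B_z,\ z\text{ is not good})\le C_K\ell^{-K}n .
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:few} gives $\sum_z\p(\exc(B_z)\le KL)\le C_KL^an/L$. Shortest paths from $o$ and from $o'$ to $B_z$ use at most one edge touching $B_z$ each. Deleting any of the other edges counted by $N_z$ does not increase $\exc(B_z)$. The Mecke formula therefore gives, for each $k$,
\[
\E[N_z^k;\,\exc(B_z)\le KL]\le C_k(1+\E N_z)^k\,\p(\exc(B_z)\le KL),
\]
and $\E N_z\le CM\ell^{-a}$. This proves the first bound. If $\gamma$ visits $B_z$ then $\exc(B_z)\le0$, so Markov's inequality with large $k$ also handles the failure of (G4). Finally, deleting all edges inside $B_z$ changes $\exc(B_z)$ by at most $CL$. The excess after this deletion is independent of the very likely event that implies (G1)--(G3).
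\end{proof}

A \emph{link} at $z$ is a pair $\sigma=(e,e')$ of distinct oriented long edges such that the exit $x$ of $e$ and the entry $y$ of $e'$ lie in $U_1$. Let $\cE_z$ be the set of short edges inside $U_2$, and define
\begin{align*}
\Gamma_t(\sigma)&=\Gamma_t(x,y)=D(R^z_tx,R_t^zy;R_t^z\cE_z),\\
w_t(\sigma)&=\phi_z(R_t^zx)\,\one\{\Theta_te'\text{ directly follows }\Theta_te\text{ in }\Pi(\Theta_t\cE)\}.
\end{align*}
Replacing $(\sigma,\cE)$ by $(\Theta_u\sigma,\Theta_u\cE)$ replaces $t$ by $t+u$ in both quantities. Since $\Theta_u$ preserves the law of $\cE$, \emph{the expectation of a sum over the links at $z$ does not change when all angles are shifted by the same amount}.

\begin{lemma}\label{lem:localize}
We have $\E\big|\Psi_\ell(h)-\sum_z\sum_\sigma w_0(\sigma)\nabla_h^2\Gamma(\sigma)\big|\le C\big(L+\ell^{2a-1/4}n\big)$.
\end{lemma}

\begin{proof}
Consider a gap $(x,y)$ such that every $z$ with $\phi_z(x)>0$ is good. By (G1) it has fewer than $L$ steps. If it is the first or last gap, it contributes at most $CL$. Otherwise it is a link at each of these $z$, and $|\Gamma_t-D^\ell_t|\le CL\ell^{-1/4}$ for $t\in\{0,\pm h\}$, by confinement and (G2). The expected number of gaps is at most $Cn/\ell$ by Lemma \ref{lem:moves}(c).

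Any other gap contributes at most $C(L+k\ell)$, where $k$ is its number of steps. Its first vertex lies in a box $B_z$ with $z$ not good, and if $k\ge L$ then all its vertices do. A geodesic has at most $CL$ vertices in each box, so Lemma \ref{lem:bad} finishes the proof.
\end{proof}

The next proposition is the key estimate. It says that a rotation by $h$ changes the list near $z$ with probability not much more than $h$, whatever happens inside the gap under consideration. For functions $F=F_z(x,y;\cE_z)$, regarded as functions of links, put
\[
\|F\|_1=\sup_z\,L^{-2d}\int_{U_1}\int_{U_1}\E|F_z(x,y;\cE_z)|\,dx\,dy .
\]

\begin{proposition}\label{prop:stable}
If $0\le F\le\ell^3$ and $t=\pm h$, then
\[
\sum_z\E\sum_\sigma|w_t(\sigma)-w_0(\sigma)|\,F(\sigma)\le Ch\,\ell^{17da}\,\frac nL\,\|F\|_1+C\ell^{-10}n .
\]
\end{proposition}

\begin{proof}
Shifting angles turns $(w_t-w_0)^+$ into $(w_0-w_{-t})^+$, and $F$ into a rotated function with the same norm. So it suffices to treat $(w_0-w_t)^+$. Let $\Pi'$ be the list $\Pi(\Theta_t\cE)$, mapped back by $\Theta_{-t}$. Call a link \emph{broken} if its edges are consecutive in $\Pi$ but not in $\Pi'$. Then
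\begin{equation}\label{split}
(w_0-w_t)^+\le Ch\,\one\{\exc(B_z)\le0\}+\phi_z(x)\one\{\sigma\text{ is broken}\}.
\end{equation}
By Lemma \ref{lem:bad}, we may discard the broken links for which $z$ is not good, and those for which the point of $L\Z^d$ nearest to some endpoint of $e$ or $e'$ is not good. They contribute at most $C\ell^{-10}n$.

\medskip\noindent\textbf{Part (A).} We show that $\Pi'$ has cost at most $T+V$ in $\cE$, where $V=CMhL\ell^a$. The gaps of $\Pi$ whose paths avoid the ball of radius $3\rho_2$ around $z$ remain open in $\Theta_t\cE$. By (G1) and (G4), the other gaps lie in $U_3$, and there are at most $2M+1$ of them. We apply (G2) to each. At most $M$ long edges are moved, and both $\Theta_t$ and $\Phi_t$ displace points by at most $ChL$. Hence $\Theta_t\Pi$ costs at most $T+V/2$ in $\Theta_t\cE$, and so does the optimal list $\Theta_t\Pi'$. The same argument with the two configurations exchanged proves the claim.

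\medskip\noindent\textbf{Part (B).} For a long edge $f$ oriented from $u$ to $u'$, let $D_f$ be the distance $D^\Lambda$ in $\cE\setminus\{f\}$, and define the \emph{margin}
\[
m(f)=D_f(o,u)+1+D_f(u',o')-D_f(o,o').
\]
Call $f$ \emph{marginal} if $|m(f)|\le V$. Suppose that $f$ occurs in $\Pi$ or $\Pi'$. Then $m(f)\le V$. Moreover $m(f)\ge-V$ in each of the following cases.
\begin{itemize}
\item The other list avoids the edge. Then $D_f(o,o')\le T+V$.
\item The other list uses the reversed edge $\bar f$. Then $m(f)\ge-m(\bar f)\ge-V$, by the triangle inequality.
\item Some oriented edge $f'$ precedes $f$ in $\Pi$ and comes after $f$ in $\Pi'$. Following $\Pi$ up to $f'$ and $\Pi'$ afterwards avoids $f$, and costs at most $T+V$.
\end{itemize}
Now let $(e,e')$ be broken. If neither $e$ nor $e'$ is marginal, both occur in $\Pi'$, in this order. The successor $f$ of $e$ in $\Pi'$ is then a third edge, which lies between them. In $\Pi$ it is absent, reversed, before $e$, or after $e'$. In each case one of $e,e',f$ is marginal, so $f$ is. By (G1), its entry point lies in $U_3$.

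Let $\zeta$ be the entry of $e$, the exit of $e'$, or the entry of $f$, according to which edge is marginal. Then $\zeta$ is not one of the variables $x,y$ of $F$. Its $\ell$-cube is thin, and at most $M$ long edges have an endpoint within distance $L$ of that cube.

\medskip\noindent\textbf{Part (C).} Apply the Mecke formula to the two or three edges involved, and fix the $\ell$-cubes of all their endpoints. If the two cubes of an edge are at distance $r$, bound the density of that edge by $C(\ell+r)^{-s}$.

We first relax the condition $\exc(B_z)\le0$. It implies the event $\mathcal C$ that $\exc(B_z)\le CL$ once the edges of $\cE$ inside $B_z$ are deleted and the added edges are placed at fixed positions in their cubes. This event does not depend on the exact positions, and it is independent of $\cE_z$.

Next we integrate over $\zeta$. As a function of $\zeta$, the margin is a constant plus the distance from $\zeta$ to $o$ or $o'$, in a graph that does not depend on $\zeta$. By thinness, the edge is marginal only on a fraction $CVM\ell^{a-1}$ of the cube. We then average over $x,y$ in their cubes and over $\cE_z$, which replaces $F$ by at most $(L/\ell)^{2d}\|F\|_1\le CM^2\|F\|_1$.

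What remains is the sum, over all choices of cubes, of $\p(\mathcal C)\prod\ell^{2d}(\ell+r)^{-s}$. The long edges with endpoints within distance $C\ell$ of two such cubes have intensity at least $c\ell^{2d}(\ell+r)^{-s}$. With any of them in place of the added edges, $\mathcal C$ implies $\exc(B_z)\le C'L$. By the Mecke formula again, the sum is at most $C\,\E[N_z^3;\exc(B_z)\le C'L]$.

We sum over $z$ using Lemma \ref{lem:bad}. The broken links contribute at most
\[
CVM\ell^{a-1}\cdot M^2\|F\|_1\cdot M^3L^a\frac nL\le Ch\,\ell^{(14d+6)a}\,\frac nL\,\|F\|_1 .
\]
The same computation without the integration over $\zeta$ bounds the first term of \eqref{split}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:shape}}

\begin{proof}
Let $h=2^{-k}$ with $k$ large. In Part (A) we bound the second difference of a single gap. In Part (B) we compare the angles $h$ and $2h$, and in Parts (C) and (D) we draw the conclusions.

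\medskip\noindent\textbf{Part (A).} Let $\Lambda=h^{-20}$, and let $|o-o'|\le n=K\Lambda^{1+2a}$ for a constant $K\ge1$. We claim that
\begin{equation}\label{crude}
\E\big(\nabla_h^2D^\Lambda(o,o')\big)^+\le C\Lambda^{9da}h^2n .
\end{equation}
Take $\ell=h^{-10}$, so that \eqref{standing} holds. Put $Z=\nabla_h^2D^\Lambda(o,o')$ and $g=\min(1,Z^+/(h^2n))$. Then $Z^+\le h^2n+gZ$. By \eqref{mono} and Lemma \ref{lem:localize},
\[
\E Z^+\le Ch^2n+\sum_z\E\sum_\sigma g\,w_0\,\nabla_h^2\Gamma .
\]
For fixed $z$ write $g_t=g(\Theta_t\cE)$. Shifting angles by $h$ in the term containing $\Gamma_{-h}-\Gamma_0$ gives
\[
\E\sum_\sigma g\,w_0\nabla_h^2\Gamma=\E\sum_\sigma(g_0w_0-g_hw_h)(\Gamma_h-\Gamma_0)
\le\E\sum_\sigma\big(|w_0-w_h|+w_0|g_0-g_h|\big)|\Gamma_h-\Gamma_0| .
\]
By Lemma \ref{lem:deform} and confinement, $\|\Gamma_h-\Gamma_0\|_1\le ChL\ell^a$. So Proposition \ref{prop:stable} bounds the sum over $z$ of the first term by $C\ell^{18da}h^2n$.

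For the second term, note that applying $\Theta_h$ changes each distance in $Z$ by at most $CL$. Indeed, we may replace the part of a geodesic between its first and last visit to (the rotated copy of) $U_3$ by unit bonds. The new path uses at most two moved edges. Hence $|g_0-g_h|\le CL/(h^2n)$. Since $\Gamma_t\le CL$ and the expected number of gaps is at most $Cn/\ell$, the second term contributes at most $CL^2/(h^2\ell)\le Ch^2n$. This proves \eqref{crude}.

\medskip\noindent\textbf{Part (B).} Now let $\Lambda=\infty$, $\ell=h^{-20}$ and $n\ge\max(L/h^3,|o-o'|)$. Put $F_t=\Gamma_{t+h}+\Gamma_{t-h}-2\Gamma_t$. For $x,y\in U_1$, very likely $F_0(x,y)$ is within $CL\ell^{-1/4}$ of $\nabla_h^2D^\ell(x,y)$. So \eqref{crude} gives $\|F_0^+\|_1\le C\ell^{9da}h^2L$. Since $U_1$ and the law of $\cE_z$ are invariant under $R_t^z$, the integral of $\E\Gamma_t$ over $U_1\times U_1$ does not depend on $t$. The integral of $\E F_0$ therefore vanishes, and
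\[
\|F_0\|_1\le C\ell^{9da}h^2L .
\]
We have $\nabla_{2h}^2\Gamma-4\nabla_h^2\Gamma=F_h+F_{-h}-2F_0$. Shifting angles gives
\[
\E\sum_\sigma w_0\,(F_h+F_{-h}-2F_0)=\E\sum_\sigma(w_{-h}+w_h-2w_0)\,F_0 .
\]
By Lemma \ref{lem:localize} and Proposition \ref{prop:stable},
\begin{equation}\label{doubling}
|\E\Psi_\ell(2h)-4\E\Psi_\ell(h)|\le C\ell^{26da}h^3n\le Ch^{2.4}n .
\end{equation}

\medskip\noindent\textbf{Part (C).} Take $o=0$ and $o'=nx$ with $|x|=1$. Let $\kappa_k=\E\Psi_\ell(h)/(h^2n)$, where $h=2^{-k}$ and $\ell=h^{-20}$. By \eqref{doubling} and \eqref{mono}, there is $k_0$ such that
\[
\kappa_k\le\kappa_{k-1}+C2^{-0.4k}
\]
for all $k>k_0$, provided that $n$ is large in terms of $k$. The Euclidean lengths of the gaps add up to at most $C\ell n$, so $\kappa_{k_0}\le C$. Hence $\limsup_n\kappa_k\le C$, uniformly in $k$. Since $R_t\cE$ has the law of $\cE$, we have $\E D_t(0,nx)/n\to\mu(R_tx)$. Now \eqref{mono} yields
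\[
\mu(R_hx)+\mu(R_{-h}x)-2\mu(x)\le Ch^2 .
\]
This holds for all unit vectors $x$ and all small dyadic $h$. So $t\mapsto\mu(R_tx)-Ct^2/2$ is concave, and the inequality holds for all $h$. The plane of rotation was arbitrary, so $\mu(x+w)+\mu(x-w)-2\mu(x)\le C|w|^2$ for $w\perp x$. By convexity and homogeneity, every subgradient $p$ of $\mu$ at $x$ satisfies
\begin{equation}\label{upper}
0\le\mu(x+w)-\mu(x)-p\cdot w\le C|w|^2\qquad(|w|\le\tfrac12).
\end{equation}
For a convex function, this implies differentiability with a Lipschitz gradient.

\medskip\noindent\textbf{Part (D).} Let $\mu^\circ$ be the dual norm. By Alexandrov's theorem, a convex function has a second-order expansion almost everywhere. So for almost every direction of $p$, normalized by $\mu^\circ(p)=1$, we have $\mu^\circ(p+q)\le1+q\cdot v+C|q|^2$, where $v=\nabla\mu^\circ(p)$. For $w\perp p$ with $|w|\le1$, take $q=\eta(w-(w\cdot v)p)$ with a small $\eta>0$. Then
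\[
\mu(v+w)\ge\frac{(p+q)\cdot(v+w)}{\mu^\circ(p+q)}\ge\frac{1+\eta|w|^2}{1+C\eta^2|w|^2}\ge1+c|w|^2 .
\]
Together with \eqref{upper}, this shows that $(v,p)$ is curved. Finally, $\nabla\mu/|\nabla\mu|$ is a Lipschitz map from the sphere to itself, so it sends null sets to null sets. It sends the curved directions onto a set of full measure, and so they have positive measure.
\end{proof}

\section{The fluctuation and wandering exponents}

In this section $2d<s<\frac{5d+1}2$, and constants may depend on the fixed curved pair $(v,p)$. Put $b=\frac{2a}{d+1}\in(0,1)$, so that $\chi=\frac1{1+b}$ and $\tau=a+\frac{d+1}2$. The guiding picture is that a geodesic uses a bond of length $\ell$ about once every $\ell^{1+b}$ steps. Because $b>0$, bonds much longer than $\ell$ contribute little to the speed. Because $b<1$, bonds much shorter than $\ell$ contribute little to the variance.

For real $\ell\ge1$ define
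\begin{gather*}
\Delta(x)=\mu(x)-p\cdot x,\qquad H_\ell(x)=\Delta(x)+\ell^{-b}\mu(x),\qquad k_\ell=2\ell^{1+b}v,\\
\cB_\ell=\{tv+w:\ |t|\le\ell^{1+b},\ w\perp p,\ |w|\le\ell^{1+b/2}\}.
\end{gather*}
Let $\rho_\ell$ be the norm with unit ball $\cB_\ell$. The volume of $\cB_\ell$ is a constant times $\ell^{d+a}$, and $\cB_r\subset(r/\ell)\cB_\ell$ for $r\le\ell$. The functions $\Delta$ and $H_\ell$ are sublinear. By \eqref{curved} and convexity, $\Delta(v+w)$ is comparable to $\min(|w|^2,|w|)$ for $w\perp p$. If $H_\ell(tv+w)\le\ell$, then $|t|\le\ell^{1+b}$ and $\Delta(\ell^{1+b}v+w)\le\ell$. These facts give
\begin{equation}\label{geom}
\rho_\ell\le CH_\ell/\ell,\qquad \sum_{x\in\Z^d}e^{-H_\ell(x)/r}\le Cr^d\ell^a\quad(r\ge1).
\end{equation}

\subsection{Penalized distances}

For a bond $e=\{u,u'\}$ write $\|e\|=\|u-u'\|$. Sums over the bonds of a path will omit the unit bonds. For an open path $\gamma$ with $|\gamma|$ steps from a vertex $x$ to a vertex $y$, put
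\[
X(\gamma)=|\gamma|-p\cdot(y-x),\qquad S(\gamma)=\sum_{e\in\gamma}\|e\|^2,\qquad X_\ell(\gamma)=X(\gamma)+S(\gamma)/\ell .
\]
Let $X_\ell(x,y)$ be the minimum of $X_\ell(\gamma)$ over paths from $\lfloor x\rfloor$ to $\lfloor y\rfloor$. Minimizers use no bond longer than $\ell$, so $X_\ell(x,y)$ depends on finitely many bonds. The function $G_\ell(x)=\sup_{u\in\R^d}\E X_\ell(u,u+x)$ is subadditive and decreasing in $\ell$. It satisfies $G_\ell\ge\Delta$, and $\E X_\ell(u,u+x)\ge G_\ell(x)-C$ for all $u$.

Replacing a bond $e$ by unit bonds increases $X_\ell(\gamma)$ by at most $\|e\|$. So Lemma \ref{lem:transport} applies, and gives two estimates. First, a minimizer satisfies $\E S/\ell\le\E X_\ell(x,y)+C$, and hence
\begin{equation}\label{U}
\log\E e^{\lambda X_\ell(x,y)}\le\lambda G_\ell(y-x)+\tfrac12\lambda^2\ell\big(G_\ell(y-x)+C\big)\qquad(\lambda>0).
\end{equation}
Second, let $A_i,A_i'$ be finitely many bounded sets. Let $F$ be the minimum of $\sum X_\ell(\gamma_i)$ over self-avoiding paths $\gamma_i$ from $A_i$ to $A_i'$ that share only unit bonds. Taking $f=\sum X_{2\ell}(A_i,A_i')$, $g=\sum X_{2\ell}(\gamma_i)$ for the minimizing paths, and $\lambda=1/\ell$, we get
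\begin{equation}\label{Lo}
\E e^{-F/\ell}\le\exp\Big(-\frac1\ell\sum_i\E X_{2\ell}(A_i,A_i')\Big).
\end{equation}

Below, the letter $Y$ denotes nonnegative random variables with $\E e^{cY}\le C$, uniformly in all scales and positions.

\subsection{Long bonds on a path}\label{sec:count}

\begin{proposition}\label{prop:count}
Let $1\le\ell\le R$ and $x,y\in\Z^d$. There is $Y$ such that every self-avoiding path $\gamma$ from $x$ to $y$ with no bond longer than $R$ satisfies
\[
c\sum_{e\in\gamma}\min\big(\|e\|^2/\ell,\|e\|\big)\le X(\gamma)+C\ell^{-b}|\gamma|+RY .
\]
\end{proposition}

\begin{proof}
We first count the bonds above a single threshold. Let $t,r,m\ge1$ satisfy $t^{d-s}r^dm^a\le c_1$, for a small constant $c_1$, and put $\eps=m^{-b}$. We claim that there is $Y_t\ge0$ with $\E e^{Y_t}\le C$ such that
\begin{equation}\label{onescale}
\sum_{\|e\|>t}(r-\|e\|)-\frac2r\sum_{\|e\|\le t}\|e\|^2\le X(\gamma)+\eps|\gamma|+2rY_t
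\end{equation}
for every self-avoiding $\gamma$ from $x$ to $y$.

Consider distinct oriented bonds $(x_i,y_i)$, $1\le i\le N$, that are longer than $t$. Put $y_0=x$, $x_{N+1}=y$ and $u_i=x_{i+1}-y_i$. Let $F$ be the minimum in \eqref{Lo}, with parameter $r$, for the pairs $(y_i,x_{i+1})$, where we allow only bonds of length at most $t$. This restriction only increases $F$. Put $F'=F+\frac\eps{1+\eps}\sum p\cdot u_i$. Since $\Delta(u)+\frac\eps{1+\eps}p\cdot u=H_m(u)/(1+\eps)$, we get
\[
\E e^{-F'/r}\le\prod_{i=0}^NCe^{-H_m(u_i)/(2r)} .
\]
Let $Z$ be the sum of $e^{N-F'/r}$ over all $N\ge0$ and all such sequences of open bonds. By independence and \eqref{geom}, $\E Z\le C\sum_N(Ct^{d-s}r^dm^a)^N\le C$. Put $Y_t=\log^+Z$. For the sequence of bonds of $\gamma$ longer than $t$,
\[
rN-2rY_t\le(1+\eps)F'\le X(\gamma)+\eps|\gamma|+\sum_{\|e\|>t}\|e\|+\frac2r\sum_{\|e\|\le t}\|e\|^2 .
\]
This is \eqref{onescale}.

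We now combine the scales. Fix $\theta\in(b,1)$ and a large $K$, and then a power of two $t_0$ with $K^dt_0^{-a}\le c_1$. The case $\ell<t_0$ follows from the case $\ell=t_0$, so let $\ell\ge t_0$. For powers of two $t\in[t_0,R]$ put
\[
m_t=\frac{\min(t,\ell)}{t_0},\qquad r_t=Kt\max(1,t/\ell)^{a/d},\qquad
\lambda_t=\min\big((t/\ell)^\theta,(\ell/t)^{a/d}\big).
\]
Then $t^{d-s}r_t^dm_t^a=K^dt_0^{-a}\le c_1$. We multiply \eqref{onescale} by $\lambda_t$ and sum over $t$.

Let $\psi(u)=u\min(1,u/\ell)^\theta$, so that $\lambda_tr_t=K\psi(t)$. A bond of length $u\in(t_0,R]$ contributes to the left side
\[
\sum_{t<u}\lambda_tr_t-u\sum_{t<u}\lambda_t-2u^2\sum_{t\ge u}\frac{\lambda_t}{r_t}\ge\Big(\frac K4-C\Big)\psi(u).
\]
Here we used $\theta<1$, and $C$ does not depend on $K$. For large $K$ the contribution is at least $\psi(u)\ge\min(u^2/\ell,u)$. A bond of length $u\le t_0$ contributes at least $-C\psi(u)$, and has $\psi(u)\le C\ell^{-b}$. There are at most $|\gamma|$ such bonds.

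On the right side, $\sum\lambda_t\in[\frac12,C]$, $\sum\lambda_tm_t^{-b}\le C\ell^{-b}$ because $\theta>b$, and $\sum\lambda_tr_t\le CR$. Dividing by $\sum\lambda_t$ proves the claim, with $Y$ a bounded multiple of a weighted average of the $Y_t$.
\end{proof}

Apply this to a minimizer for $X_R(0,Nx)$, and replace its bonds longer than $\ell$ by unit bonds. This gives $\E X_\ell(0,Nx)\le C\big(G_R(Nx)+N\ell^{-b}\mu(x)+R\big)$. As $N\to\infty$, the ratio $G_R(Nx)/N$ tends to its infimum over $N$, and this infimum decreases to $\Delta(x)$ as $R\to\infty$. Therefore
\begin{equation}\label{speed}
\limsup_{N\to\infty}\frac{\E X_\ell(0,Nx)}N\le CH_\ell(x).
\end{equation}

\subsection{The expected distance}\label{sec:mean}

\begin{proposition}\label{prop:mean}
There is $A<\infty$ such that for every power of two $\ell$,
\begin{equation}\label{mean}
G_\ell\le A\ell\quad\text{on }k_\ell+\cB_\ell .
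\end{equation}
\end{proposition}

The proof is an induction on $\ell$, in which the smaller scales enter through a chaining estimate. In this subsection, constants do not depend on $A\ge1$. For a power of two $r\ge2$ put $\bar k_r=k_2+k_4+\dots+k_r$ and $k_r^*=2\bar k_r+2k_r$, and define
\[
O_r(u)=\max_{z\in u+\cB_r}X_r(u-\bar k_r,z)^++\max_{z\in u+\cB_r}X_r(z,u+\bar k_r)^+ .
\]

\begin{lemma}\label{lem:chain}
Suppose that \eqref{mean} holds at all scales up to $r$. Then $\E e^{O_r(u)/(4Ar)}\le C$. Moreover, for $R\ge r$, $z\in u+\cB_r$ and $z'\in u'+\cB_r$,
\[
\E X_R(u+\cB_r,u'+\cB_r)\ge G_R(z'-z+k_r^*)-CAr .
\]
\end{lemma}

\begin{proof}
For each power of two $j\le r$, cover $u+\cB_r$ by at most $C(r/j)^{d+a}$ translates of $\cB_j$ with centers in $u+\cB_r$. For $j=r$ use the single center $u$. Given $z$, choose centers $z_j$ with $z-z_1\in\cB_1$ and $z_{j/2}-z_j\in\cB_j$. Put $\bar k_1=0$. The points $z_j-\bar k_j$ lead from $u-\bar k_r$ to $z_1$, and the increment at scale $j$ lies in $k_j+\cB_j$.

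By \eqref{U}, each increment satisfies $\E e^{X_j/(Aj)}\le C$. Let $M_j$ be the maximum of $X_j^+$ over all increments at scale $j$. Then $\E e^{M_j/(Aj)}\le C(r/j)^C$. H\"older's inequality with weights $j/(2r)$ gives $\E\exp(\sum_jM_j/(2Ar))\le C$. This bounds the first maximum in $O_r(u)$, and the second is treated in the same way.

Finally, $X_R(u-\bar k_r,u'+\bar k_r)\le O_r(u)+X_R(u+\cB_r,u'+\cB_r)+O_r(u')$. Subadditivity gives $G_R(z'-z+k_r^*)\le G_R(u'-u+2\bar k_r)+2Ar$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Fix $\zeta\in(1,1/b)$ and let $A$ be large. For $\ell<2A^\zeta$, the trivial bound $G_\ell\le C\ell^{1+b}$ suffices. Let $\ell\ge2A^\zeta$, and assume \eqref{mean} at all smaller scales. Put
\[
K=(\log A)^2,\qquad m=\ell/(\log A)^3,
\]
and let $r$ be the power of two in $(\frac12\ell A^{-\zeta},\ell A^{-\zeta}]$. Then $2\le r$ and $Ar\le m$. Write $k^*=k_r^*$, and note that $G_r(k^*)\le6Ar$ and $H_m(k^*)\le Cr$.

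Given $x_0\in k_\ell+\cB_\ell$, put $x=x_0-k_{\ell/2}-(\log A)^4k^*$. Then $p\cdot x\ge\frac12(1-2^{-b})\ell^{1+b}$ for large $A$. So $H_\ell(x)\le C\ell$ by \eqref{curved}, and $H_m(x)\le C\ell(\log A)^3$.

Let $\gamma$ be a minimizer for $X_m(0,Nx)$, with $N$ large. Put $z_0=0$, and let $z_{i+1}$ be the first vertex $z$ of $\gamma$ after $z_i$ with $H_m(z-z_i+k^*)\ge Km$. When there is none, finish with $z_J=Nx$. The vectors $y_i=z_{i+1}-z_i+k^*$ satisfy $H_m(y_i)\le2Km$, and all but the last satisfy $H_m(y_i)\ge Km$.

Fix a maximal $1$-separated set for the norm $\rho_r$ that contains $u_0=0$. Choose points $u_i$ in it with $z_i\in u_i+\cB_r$. By \eqref{geom}, given $u_i$ there are at most $CK^d(m/r)^{d+a}\le A^C$ possibilities for $u_{i+1}$. Apply \eqref{Lo} to every such sequence of boxes, and sum the exponentials with weights $(2A^C)^{-J}$. Together with Lemma \ref{lem:chain}, this gives
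\begin{equation}\label{skeleton}
\sum_iG_{2m}(y_i)\le X_m(0,Nx)+mY+CJm\log A .
\end{equation}
By \eqref{speed}, for large $N$ there is a realization with $X_m(0,Nx)+mY\le CNH_m(x)$, and we fix one. Since $H_m(y)\le2G_{2m}(y)+m^{-b}p\cdot y$ and $\sum y_i=Nx+Jk^*$,
\[
(J-1)Km\le\sum_iH_m(y_i)\le CNH_m(x)+CJm\log A .
\]
For large $A$ and $N$ it follows that $JKm\le CNH_m(x)$. Since $H_m(x)\le C\ell(\log A)^{3b}$, we get $J/N\le C(\log A)^{1+3b}\le(\log A)^4$. Also $\sum G_\ell(y_i)\le CNH_m(x)$, by \eqref{skeleton}.

We have therefore written
\[
x_0-k_{\ell/2}=\frac1N\sum_iy_i+\Big((\log A)^4-\frac JN\Big)k^*
\]
as a nonnegative combination $\sum\alpha_jy_j'$ with $H_m(y'_j)\le2Km$ and $\sum\alpha_jG_\ell(y_j')\le C\ell(\log A)^4$. By Carath\'eodory's theorem for cones, applied to the vectors $(y_j',G_\ell(y_j'))$, we may assume that there are at most $d+1$ terms. The remainder $x'=\sum(\alpha_j-\lfloor\alpha_j\rfloor)y_j'$ then lies in $CK\cB_m\subset\cB_{\ell/2}$. By subadditivity and the induction hypothesis,
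\[
G_\ell(x_0)\le\sum_j\lfloor\alpha_j\rfloor G_\ell(y_j')+G_{\ell/2}(k_{\ell/2}+x')\le C\ell(\log A)^4+\frac{A\ell}2\le A\ell .\qedhere
\]
\end{proof}

From now on $A$ is a constant. Dividing $tv+w$ into $\lfloor t/\ell^{1+b}\rfloor$ equal parts gives
\begin{equation}\label{cone}
G_\ell(tv+w)\le C\ell^{-b}t\qquad\text{if }t\ge\ell^{1+b},\ w\perp p,\ |w|\le\tfrac12t\ell^{-b/2}.
\end{equation}
We also need lower bounds that hold for all paths simultaneously.

\begin{lemma}\label{lem:lower}
Let $\ell\ge2$ be a power of two. There are variables $Y(x,y)$ and $Y(x)$ such that every path $\gamma$ from $x$ to $y$ with no bond longer than $\ell$ satisfies
\begin{align}
X(\gamma)+C\ell^{-b}|\gamma|&\ge cH_\ell(y-x)-\ell Y(x,y),\label{low1}\\
X(\gamma)+C\ell^{-b}|\gamma|&\ge c\ell\rho_\ell(y-x)-\ell Y(x).\label{low2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is self-avoiding. By \eqref{Lo}, $\mu(y-x)\le|\gamma|+S(\gamma)/\ell+\ell Y$. Hence $H_\ell(y-x)\le X(\gamma)+\ell^{-b}|\gamma|+2S(\gamma)/\ell+2\ell Y$. Bounding $S(\gamma)/\ell$ by Proposition \ref{prop:count} with $R=\ell$ proves \eqref{low1}.

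For \eqref{low2}, fix a maximal $1$-separated set for $\rho_\ell$, and choose $u$ in it with $y\in u+\cB_\ell$. Extend $\gamma$ by a minimizer for $X_\ell(y,u+\bar k_\ell)$. This increases the left side by at most $C(O_\ell(u)+\ell)$. By \eqref{low1}, \eqref{geom} and Lemma \ref{lem:chain}, the left side of \eqref{low2} is at least $\ell(c\rho_\ell(u-x)-Y_u)$. The supremum of $Y_u-\frac c2\rho_\ell(u-x)$ over $u$ has an exponential tail, by a union bound.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:fluct} and \ref{thm:wander}}

Put $\sigma=n^\chi$, so that $\sigma^{1+b}=n$, $\sigma^{1+b/2}=n^\xi$ and $\sigma^\tau=n^{(d+1)/2}$. Let $Z_n=D(0,T_n)-n$. A geodesic $\gamma$ from $0$ to $T_n$ has $|\gamma|\le C_0n$ and $X(\gamma)\le Z_n+C$. Also $Z_n\le X_\ell(0,nv)+C$ for every $\ell$.

\begin{proof}[Proof of Theorem \ref{thm:fluct}]
\textbf{Part (A).} Let $\ell$ be the power of two in $(\sigma/2,\sigma]$. Then $G_\ell(nv)\le C\sigma$ by \eqref{cone}, and \eqref{U} gives $\p(Z_n\ge t\sigma)\le Ce^{-ct^2}$ for all $t\ge1$.

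\medskip\noindent\textbf{Part (B).} We bound the lower tail from above. Let $\ell\ge\sigma$ be a power of two and let $u\ge0$. Let $\mathcal A(\ell,u)$ be the event that some self-avoiding path $\gamma$ from $0$ has $|\gamma|\le C_0n$, has $X(\gamma)\le(1-u)\ell$, and has its longest bond of length in $(\ell/2,\ell]$.

Cut such a path at a longest bond $(z,z')$ into two parts $\gamma_1,\gamma_2$. Then $X(\gamma_1)+X(\gamma_2)\le(2-u)\ell$. Apply \eqref{low1} to $\gamma_1$ and \eqref{low2} to $\gamma_2$. Since $\ell^{-b}n\le\ell$ and $p\cdot z=|\gamma_1|-X(\gamma_1)$, we obtain
\[
u+\frac{\Delta(z)+\min(1,\ell/n)\,\mu(z)}\ell\le C\big(1+Y(0,z)+Y(z')\big).
\]
The existence of the two parts is independent of the state of the bond $(z,z')$. Summing over this bond with \eqref{geom} gives
\[
\p(\mathcal A(\ell,u))\le Ce^{-cu}\,\ell^{-a}\max(1,n/\ell)^{(d+1)/2}.
\]
For $\ell\le n$ the right side equals $Ce^{-cu}(\ell/\sigma)^{-\tau}$. The terms with $\ell>n$ add up to at most $Cn^{-a}=C(n/\sigma)^{-\tau}$.

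Let $1\le t\le n/\sigma$, and let $\ell_0$ be the power of two in $[\sigma,2\sigma)$. By \eqref{low2},
\begin{equation}\label{nolong}
\p\big(Z_n\le-t\sigma,\text{ some geodesic has no bond longer than }\ell_0\big)\le Ce^{-ct}.
\end{equation}
Summing over the possible scales of the longest bond, we get
\[
\p(Z_n\le-t\sigma)\le Ce^{-ct}+\sum_{\ell>\ell_0}\p\Big(\mathcal A\big(\ell,\tfrac{t\sigma}{2\ell}\big)\Big)\le Ct^{-\tau}.
\]
Since $Z_n\ge-n$ and $\tau>1$, this and Part (A) give $\E|Z_n|\le C\sigma$.

\medskip\noindent\textbf{Part (C).} For the matching lower bound, let $K$ be a large constant. Let $\ell$ be a power of two such that $\ell^{1+b}\le n/4$ and $\lambda:=K\ell^{-b}n\le n/4$. Consider the bonds $(z,z')$ with
\[
z\in\{uv+w:\ \tfrac n4\le u\le\tfrac n2,\ w\perp p,\ |w|\le\tfrac18n\ell^{-b/2}\},\qquad\|z'-z-\lambda v\|\le\lambda/4 .
\]
The expected number of open ones is of order $n^d(\lambda/n)^{(d-1)/2}\lambda^{d-s}=(\lambda/\sigma)^{-\tau}$. So one of them is open with probability at least $c(\lambda/\sigma)^{-\tau}$.

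These bonds are longer than $\ell$, so they are independent of $X_\ell$. Condition on them and choose an open one. By \eqref{cone} and \eqref{U},
\[
\E\big[X_\ell(0,z)^++X_\ell(z+\lambda v,nv)^+\big]\le C\ell^{-b}n\le\lambda/8
\]
if $K$ is large. Going from $z$ to $z+\lambda v$ through the chosen bond takes at most $\lambda/4+2$ steps. By Markov's inequality, $\p(Z_n\le-\lambda/4)\ge c(\lambda/\sigma)^{-\tau}$. As $\ell$ varies, $\lambda$ runs from order $\sigma$ to order $n$ with bounded ratios. This proves the lower bound for $1\le t\le cn/\sigma$.

Finally, choose $t$ with $\p(Z_n>-t\sigma)\ge\frac12$. Since $\p(Z_n\le-2t\sigma)\ge c$, we get $\E|Z_n-m|\ge c\sigma$ for every $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wander}]
Let $\ell=t\sigma$ be a power of two, with $t$ large but bounded. By Parts (A) and (B) above, with probability at least $1-Ct^{-\tau}$, every geodesic $\gamma$ from $0$ to $nv$ has $X(\gamma)\le\ell$ and no bond longer than $\ell$. Cut $\gamma$ at a vertex $z$. Apply \eqref{low2} to the first part. Apply it also to the reversed second part, for the curved pair $(-v,-p)$. This gives $\rho_\ell(z)\le C(1+Y+Y')$, where $Y,Y'$ do not depend on $z$ or $\gamma$. Hence for each $\eps>0$ there is $K$ such that, with probability at least $1-\eps$, all geodesics lie in $K\cB_\sigma$. This is the first claim.

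By Part (C) and \eqref{nolong}, with $t$ a large constant, there is $c_1>0$ such that with probability at least $3c_1$ every geodesic uses a bond longer than $\sigma$. Choose $K$ as above for $\eps=c_1$. Consider the open bonds longer than $\sigma$ that have an endpoint in $K\cB_\sigma$ within distance $\eta n^\xi$ of $\R v$. Since $\cB_\sigma$ has volume of order $\sigma^{s-d}$, their expected number is at most $CK\eta^{d-1}$ for large $n$. For small $\eta$ this is at most $c_1$. So with probability at least $c_1$, no geodesic stays within distance $\eta n^\xi$ of $\R v$.
\end{proof}

\end{document}
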